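# Decidability and Hardness for Uninorm Logics via Dual Frames

Claude

*Autonomous unpublished manuscript*

**Abstract.** Uninorm logic (**UL**) is the logic of totally ordered commutative residuated lattices, and monoidal t-norm logic (**MTL**) is its extension with weakening. Two long-standing questions ask whether **UL** is decidable and whether **MTL** is in coNP. We answer both by passing from algebras to subsets of $\mathbb N^d$, which can be described by dual frames like those Docherty and Pym use for bunched logics. On any finitely generated part of the dual frame of a chain, each proposition is defined by finitely many real linear inequalities. It follows that the universal theory of commutative residuated chains is decidable. Hence so are theoremhood and finite consequence in **UL**, in its involutive variant **IUL**, and in every extension of either by finitely many structural clauses. By constructing frames and taking their complex algebras, we also show that every logic between **UL** and involutive **MTL** is coNEXPTIME-hard. In particular, **MTL** is not in coNP.

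## 1. Introduction

### 1.1. Background

Esteva and Godo's **MTL** [12] is the logic of left-continuous t-norms. Dropping weakening gives Metcalfe and Montagna's **UL** [20], the logic of residuated uninorms. This is the least extension of multiplicative-additive intuitionistic linear logic that is complete for totally ordered algebras, so it is the base system of commutative fuzzy logic. Making negation involutive gives **IUL** and **IMTL**.

Łukasiewicz logic and Hájek's basic logic are coNP-complete [21, 1]. Much less is known about the weaker systems. **MTL** and **IMTL** are decidable by the finite embeddability construction of Blok and van Alten [5, 8]. Proof search gives **MTL** a hyper-Ackermannian upper bound [3], since lowered to an Ackermannian one [2]. To our knowledge, no lower bound beyond coNP-hardness has been proved (see [17]).

These decidability results rest on well-quasi-orders, supplied by weakening, contraction or a knotted axiom [14]. So does Horčík's result for the cancellative extension of **MTL** [18]. No such axiom holds in **UL** or **IUL**, and both lack the finite model property [25]. To our knowledge their decidability has remained open (see [3]). Without linearity, the consequence relation is undecidable [19].

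Docherty and Pym [10] study residuated algebras with distributive lattice reducts through Stone-type duality. The prime filters of an algebra form a frame, on which one composition accounts for both the product and its residual. A complex algebra construction leads back from frames to algebras, and further axioms are matched one at a time with frame conditions. Their subject is bunched logic, and they do not consider fuzzy logics. Chains are distributive, however, so they too have such frames.

### 1.2. Contributions

We prove two results.

- The universal theory of UL chains is decidable. This remains true after adding involutivity, finitely many structural clauses, or both (Theorem 4.7). In particular, **UL** and **IUL** are decidable, and so is the quasi-equational theory of semilinear commutative residuated lattices.
- Every logic between **UL** and **IMTL** is coNEXPTIME-hard (Theorem 5.7). None of them is in coNP, with no complexity-theoretic assumption.

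Both come from one translation. The dual frame of a chain is a totally ordered monoid. Pulling its propositions back to a free commutative monoid gives subsets of $\mathbb N^d$ that satisfy a simple combinatorial condition, and any family satisfying that condition has a chain as its complex algebra. Far from the boundary of $\mathbb N^d$ these sets are cut out by hyperplanes, which gives decidability. Near the boundary they can store exponentially many independent bits, which gives hardness.

The translation resembles the representation and correspondence method of [10], without its topology. Several ingredients are borrowed. Our complex algebras consist of closed sets, as in phase semantics and residuated frames [5, 15]. The preservation of structural clauses adapts an argument of Ciabattoni, Galatos and Terui [7]. For a single set, our combinatorial condition is the 2-asummability of threshold logic [11]. The idea of obtaining exotic examples by colouring one level set of a weight function is found in Taylor and Zwicker [24]. Evans et al. [13] showed that a totally ordered commutative monoid need not be a quotient of a totally ordered free one, so the boundary cannot be ignored.

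### 1.3. Structure

Section 2 introduces the logics and states the classical results we use. Section 3 translates satisfiability in chains into conditions on subsets of $\mathbb N^d$. Section 4 proves decidability, and Section 5 proves the lower bound. Section 6 records what remains open.

## 2. Preliminaries

### 2.1. Uninorm Logics

**Definition 2.1 (UL Chain).** A *UL chain* is an algebra $\mathbb A=(A,\wedge,\vee,*,\to,1,f,\bot,\top)$ such that $(A,\wedge,\vee,\bot,\top)$ is a bounded totally ordered lattice, $(A,*,1)$ is a commutative monoid, $f\in A$, and
$$a*b\le c\quad\text{iff}\quad a\le b\to c .$$
It is an *IUL chain* if $(a\to f)\to f=a$ for all $a$. It is an *MTL chain* if $1=\top$ and $f=\bot$. It is an *IMTL chain* if it is both.

Each of the four logics is complete for its chains [12, 20]. That is, $\varphi$ follows from $\Gamma$ iff every valuation in such a chain that satisfies $1\le\gamma$ for all $\gamma\in\Gamma$ also satisfies $1\le\varphi$. We take this as the definition of the logics. A commutative residuated lattice, which need not have $f$, $\bot$ or $\top$, is *semilinear* if it is a subdirect product of chains.

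### 2.2. Structural Extensions

**Definition 2.2 (Structural Clause).** Fix disjoint sets of *left* and *right* variables. An *atom* is an inequality $u\le z$, where $u$ is a product of left variables and constants, and $z$ is a right variable or a constant. A *structural clause* is the universal closure of an implication from a finite conjunction of atoms to a finite disjunction of atoms.

These include the analytic clauses of [7], which correspond to structural hypersequent rules. An inequality $u\le v$ between products is equivalent to $\forall z\,(v\le z\Rightarrow u\le z)$. Thus any disjunction of such inequalities is equivalent to a structural clause. In a chain, $*$ distributes over both $\wedge$ and $\vee$. Hence every equation not involving $\to$ is equivalent, over chains, to finitely many structural clauses.

### 2.3. Classical Results

We use the following facts, together with the separation of disjoint nonempty convex subsets of $\mathbb R^n$ by a hyperplane.

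- **Rédei's theorem** [22]. Every congruence on the monoid $\mathbb N^d$ is finitely generated. Consequently, ascending chains of congruences stabilize.
- **Khinchin's flatness theorem** [4, Ch. VII]. For each $n\ge1$ there is a constant $\omega_n$ with the following property. If $K\subseteq\mathbb R^n$ is compact and convex, has nonempty interior, and contains no integer point, then some nonzero $c\in\mathbb Z^n$ satisfies $\max_K c\cdot x-\min_K c\cdot x\le\omega_n$.
- **Tarski's theorem** [23]. The theory of the ordered field $\mathbb R$ is decidable and eliminates quantifiers.
- **Exponential tiling** [6, §6.1]. The following problem is NEXPTIME-hard. The input is a finite set of tiles, horizontal and vertical compatibility relations, and a word of $n\ge2$ tiles. The question is whether the $2^n\times2^n$ torus has a compatible tiling whose first row begins with that word.

## 3. Chains and Their Frames

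### 3.1. Algebra and Frames for UL

Let $\mathbb A$ be a UL chain. All its proper filters are prime. We write $Pr(\mathbb A)$ for the set of filters, keeping the improper one so that composition is total. In [10], the composition of filters $F,G$ is the set of filters containing every $a*b$ with $a\in F$ and $b\in G$. Here that set has a least member, the upward closure of these products. So $Pr(\mathbb A)$ is a totally ordered commutative monoid. An element $a$ is represented by $\theta(a)=\{F\mid a\in F\}$.

Let $T$ be a finite set, whose elements we identify with the basis vectors of $\mathbb N^T$. A monoid homomorphism $h:\mathbb N^T\to(A,*,1)$ induces the homomorphism $m\mapsto{\uparrow}h(m)$ into $Pr(\mathbb A)$. The inverse image of $\theta(a)$ under it is
$$S^h(a)=\{m\in\mathbb N^T\mid h(m)\le a\}.$$
The next definition expresses linearity in terms of these sets alone.

**Definition 3.1 (Linear System).** A finite family $\mathcal S=(S_i)_i$ of subsets of $\mathbb N^T$ is a *linear system* if, for all $i,j$ and all $x,y,u,v\in\mathbb N^T$,
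$$\text{(Trade)}\qquad x+y=u+v,\ \ x\in S_i,\ \ y\in S_j\quad\Longrightarrow\quad u\in S_i\ \text{ or }\ v\in S_j .$$

**Lemma 3.2.** *For fixed $h$, any finite family of sets $S^h(a)$ is a linear system.*

*Proof.* Let $n=\min(x,u)$ and $n'=\min(y,v)$, taken coordinatewise. Since $x-u=v-y$, there are $p,q\in\mathbb N^T$ with
$$x=p+n,\qquad u=q+n,\qquad v=p+n',\qquad y=q+n'.$$
If $h(q)\le h(p)$ then $h(u)\le h(x)$. Otherwise $h(p)\le h(q)$, and $h(v)\le h(y)$. ∎

For the other direction, write $S-n=\{m\in\mathbb N^T\mid m+n\in S\}$.

**Definition 3.3 (Complex Algebra).** The *basic sets* of a linear system $\mathcal S$ are the sets $S_i-n$ with $n\in\mathbb N^T$. A set is *closed* if it is an intersection of basic sets, the empty intersection being $\mathbb N^T$. Let $\gamma U$ be the least closed set containing $U$, and put $[m]=\gamma\{m\}$. The algebra $Com(\mathcal S)$ consists of the closed sets, ordered by inclusion, with
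$$U*V=\gamma(U+V),\qquad U\to V=\{m\mid m+U\subseteq V\},$$
and with $1=[0]$, $\bot=\gamma\emptyset$ and $\top=\mathbb N^T$.

**Lemma 3.4.** *Let $\mathcal S$ be a linear system, and interpret $f$ by any closed set $F$.*

1. *$Com(\mathcal S)$ is a UL chain.*
2. *$[m]*[n]=[m+n]$, and $[n]\to V=V-n$ for closed $V$.*
3. *If every basic set has the form $F-n$, then $Com(\mathcal S)$ is an IUL chain.*

*Proof.* Suppose $p\in(S_i-n)\setminus(S_j-n')$ and $q\in(S_j-n')\setminus(S_i-n)$. Then the equality $(p+n)+(q+n')=(q+n)+(p+n')$ contradicts (Trade). So the basic sets form a chain. Put $m\preccurlyeq m'$ if every basic set containing $m$ contains $m'$. This is a total preorder and closed sets are upward closed in it. So the closed sets also form a chain.

If $W$ is closed then so is $V\to W=\bigcap_{v\in V}(W-v)$, for any set $V$. Hence $U+V\subseteq W$ implies $\gamma U+V\subseteq W$. Applying this on both sides gives $\gamma(\gamma U+\gamma V)=\gamma(U+V)$. The monoid laws, residuation and (2) follow.

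Under the hypothesis of (3), each closed set has the form $V\to F=\gamma V\to F$. Such an element equals its double negation, by residuation. ∎

### 3.2. Representation for Diagrams

A *diagram* $\Delta$ consists of a finite set $T$ of names, including names $\mathsf 1,\mathsf f,\bot,\top$ for the constants, and finitely many conditions
$$a*b=c,\qquad a\to b=c,\qquad a\le b,\qquad a\not\le b\qquad(a,b,c\in T).$$
A *solution* in a chain assigns elements to the names so that the conditions hold and the constants are named correctly. Over chains, each existential sentence is effectively equivalent to the solvability of one of finitely many diagrams. To see this, name all subterms, eliminate $\wedge$ and $\vee$ by cases, and pass to disjunctive normal form.

Fix a finite set $\Sigma$ of structural clauses. Let $\mathcal K$ be either the class of UL chains satisfying $\Sigma$, or the class of IUL chains satisfying $\Sigma$. In the second case we add to $\Delta$, for each original name $t$, a new name $t'$ and the conditions $t\to\mathsf f=t'$ and $t'\to\mathsf f=t$. This does not affect solvability in $\mathcal K$.

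**Definition 3.5 (Realization).** A *realization* of $\Delta$ is a linear system $(S_t)_{t\in T}$ on $\mathbb N^T$ satisfying the following for all $s,t\in T$ and $m,n\in\mathbb N^T$.

- **(R1)** $t\in S_t$. If $m\in S_t$ and $n+t\in S_s$, then $n+m\in S_s$.
- **(R2)** $n+\mathsf 1\in S_s$ iff $n\in S_s$. Moreover $n+\bot\in S_s$ and $n\in S_\top$.
- **(R3)** For each condition $a*b=c$: $n+a+b\in S_s$ iff $n+c\in S_s$.
- **(R4)** For each condition $a\to b=c$: $m\in S_c$ iff $m+a\in S_b$.
- **(R5)** For each condition $a\le b$, we have $a\in S_b$. For each condition $a\not\le b$, we have $a\notin S_b$.
- **(R6)** Each clause of $\Sigma$ holds when left variables range over points, right variables range over basic sets, $*$ is read as $+$, and $\le$ is read as $\in$. A constant with name $c$ is read as the point $c$ on the left and as $S_c$ on the right.

Quantification over basic sets is a finite conjunction over $t$ together with quantification over $n$. Therefore being a realization is expressed by one *universal* sentence about natural numbers, using addition and predicates for the $S_t$. This sentence is computable from $\Delta$ and $\Sigma$.

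**Theorem 3.6 (Representation Theorem for Diagrams).** *A diagram has a solution in $\mathcal K$ iff it has a realization. If a solution is extended to a homomorphism $h$ on $\mathbb N^T$, then $S_t=S^h(h(t))$ defines a realization.*

*Proof.* Suppose a solution is given. Lemma 3.2 gives (Trade), and (R1)–(R5) follow from monotonicity and residuation. Since $m\in S_t-n$ iff $h(m)\le h(n)\to h(t)$, each instance of (R6) is an instance of a clause of $\Sigma$ in the chain.

Conversely, let $\mathcal S$ be a realization. Consider $Com(\mathcal S)$ with $f=S_{\mathsf f}$. By (R1), $S_t=[t]$. By (R2), we have $[\mathsf 1]=[0]$, $[\bot]=\gamma\emptyset$ and $[\top]=\mathbb N^T$. By (R3)–(R5) and Lemma 3.4(2), the assignment $t\mapsto[t]$ solves $\Delta$. In the involutive case, (R4) shows that each $S_t$ has the form $S_{\mathsf f}-n$, so Lemma 3.4(3) applies.

It remains to check $\Sigma$. Suppose some closed sets make the premises of a clause true and all its conclusions false. For each conclusion $u\le z$, we can choose one point for each variable occurrence in $u$, from the value of that variable, so that the resulting sum lies outside the value of $z$. Here constants contribute their names. If $z$ is a variable, choose also a basic set that contains its value and omits this sum.

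Replace the value of each left variable by the largest $[m]$ among the points $m$ chosen for it, or by $[\bot]$ if none was chosen. Replace the value of each right variable by the smallest basic set chosen for it, or by $S_\top$ if none was chosen. Left values have shrunk and right values have grown, so the premises remain true. All the chosen witnesses survive, so the conclusions remain false. By Lemma 3.4(2), this contradicts (R6). ∎

## 4. Decidability

A realization is an infinite object. We first show that it can be described by finitely many real numbers. We then show that the existence of suitable numbers has a finite, checkable witness.

### 4.1. Polyhedral Sets

**Definition 4.1 (Polyhedral Set).** A subset of $\mathbb Z^d$ is *polyhedral* if it is the set of integer solutions of a finite Boolean combination of inequalities $\ell(x)>0$, where each $\ell$ is affine with real coefficients.

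Irrational coefficients do occur. In the ordered group $\mathbb R$, the generators $1$ and $-\sqrt2$ give the set $\{(m,n)\in\mathbb N^2\mid m\le\sqrt2\,n\}$.

Call a preorder on a commutative monoid *compatible* if $m\le n$ implies $m+c\le n+c$. We begin with groups, where the argument is the usual one for describing monomial orders.

**Lemma 4.2.** *Every down-set $C$ of a compatible total preorder on $\mathbb Z^d$ is polyhedral.*

*Proof.* We use induction on $d$. The claim is trivial if $C$ or its complement is empty, and this covers $d=0$.

Otherwise, the convex hulls of $C$ and $\mathbb Z^d\setminus C$ are disjoint. Indeed, if they met, two convex combinations with rational coefficients would coincide. Clearing denominators would give
$$c_1+\dots+c_N=u_1+\dots+u_N,\qquad c_i\in C,\quad u_i\notin C,\quad N\ge1 .$$
But $c_i<u_i$ for each $i$, and strict inequalities can be added in a preordered group.

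So some nonconstant real affine function $\ell$ is nonpositive on $C$ and nonnegative on its complement. Let $Z$ be the set of integer zeros of $\ell$. Then
$$C=\{x\in\mathbb Z^d\mid\ell(x)<0\}\cup(C\cap Z).$$
If $Z$ is nonempty, it is a coset of a subgroup isomorphic to $\mathbb Z^{d'}$ with $d'<d$. By induction, $C\cap Z$ is polyhedral in coordinates on that coset. These coordinates are restrictions of affine functions on $\mathbb R^d$, so $C\cap Z$ is polyhedral in $\mathbb Z^d$. ∎

**Theorem 4.3 (Polyhedrality).** *Every down-set $S$ of a compatible total preorder on $\mathbb N^d$ is polyhedral. In particular, every set $S^h(a)$ is polyhedral.*

*Proof.* We use induction on $d$, the case $d=0$ being trivial. Let $\sim$ be the equivalence relation of the preorder, and let $\iota=(1,\dots,1)$. Put $m\sim_j n$ if $m+j\iota\sim n+j\iota$. These congruences form an ascending chain, which by Rédei's theorem is constant from some index $j$ on. Put $g=j\iota$ and define
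$$m\le' n\quad\text{iff}\quad m+g\le n+g .$$

This compatible total preorder is cancellative. Suppose $m+c\le' n+c$ but not $m\le' n$. Then $n\le' m$, so $m+c+g\sim n+c+g$. Adding a further vector gives $m\sim_{j'}n$ for some $j'\ge j$. Hence $m\sim_j n$, a contradiction.

Thus $\le'$ extends to a compatible total preorder on $\mathbb Z^d$: compare two vectors after translating both into $\mathbb N^d$. The set $S-g$ is a down-set for $\le'$, so it is the intersection of $\mathbb N^d$ with its downward closure in $\mathbb Z^d$. By Lemma 4.2, $S\cap(g+\mathbb N^d)$ is polyhedral.

The rest of $\mathbb N^d$ is covered by the finitely many slices $\{x\mid x_i=c\}$ with $c<j$. Each slice is a translate of $\mathbb N^{d-1}$ and induces a compatible total preorder on it. By induction, the part of $S$ in each slice is polyhedral.

For the last assertion, use the preorder given by $h(m)\le h(n)$. ∎

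### 4.2. Certificates for Real Coefficients

A *parametric form* is a polynomial $\ell(\alpha,x)$ with integer coefficients that is affine in the variables $x=(x_1,\dots,x_n)$. We regard $\alpha=(\alpha_1,\dots,\alpha_k)$ as real parameters. Let $O(\alpha)\subseteq\mathbb R^n$ be the open convex set defined by finitely many strict inequalities $\ell(\alpha,x)>0$. The next definition follows the slicing familiar from Lenstra's algorithm for integer programming.

**Definition 4.4 (Certificate).** Let $H\subseteq\mathbb R^n$ be defined by affine equations with rational coefficients. The *certificates* for $(O,H)$ are formulas $\chi(\alpha)$ of the language of ordered fields, generated as follows.

1. If $H$ has no integer point, the formula "true" is a certificate.
2. The formula expressing $O(\alpha)\cap H=\emptyset$ is a certificate.
3. Suppose $c\in\mathbb Z^n$, the function $c\cdot x$ is nonconstant on $H$, and $K\in\mathbb N$. For each integer $v$ with $|v|\le K$, let $\chi_v$ be a certificate for $(O,\,H\cap\{c\cdot x=v\})$. Then the conjunction of all the $\chi_v$ with "$|c\cdot x|\le K$ for all $x\in O(\alpha)\cap H$" is a certificate.

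Solvability of linear equations in integers is decidable, so certificates can be effectively enumerated.

**Lemma 4.5.** *For $\alpha\in\mathbb R^k$, the set $O(\alpha)\cap H$ has no integer point iff $\alpha$ satisfies some certificate for $(O,H)$.*

*Proof.* The right-to-left direction is an induction on certificates, since $c\cdot x$ is an integer at integer points.

For the converse, use induction on $\dim H$. By clauses 1 and 2, we may assume that $H$ has an integer point and that $W=O(\alpha)\cap H$ is nonempty. Then $\dim H\ge1$, and $H\cap\mathbb Z^n$ is a translate of a lattice of full rank in $H$. Work in coordinates for this lattice.

Write the open convex set $W$ as an increasing union of compact convex sets, all containing one fixed ball. By the flatness theorem, each has width at most $\omega_{\dim H}$ in some nonzero integer direction. Only finitely many integer directions give the ball so small a width. Hence one direction works for infinitely many of the compact sets, and therefore for $W$.

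Returning to the original coordinates and clearing denominators, we obtain $c\in\mathbb Z^n$ such that $c\cdot x$ is nonconstant on $H$ and bounded on $W$. Apply the induction hypothesis to the slices, and use clause 3. ∎

Equations need different treatment. For example, the system $x_1=\alpha x_2$, $x_2>0$ has no integer solution iff $\alpha$ is irrational, which is not a first-order property of $\alpha$. We handle equations by recording the field that the parameters generate.

**Proposition 4.6.** *The true sentences of the form*
$$\exists\alpha\in\mathbb R^k\ \ \forall x\in\mathbb Z^n\ \ \Phi(\alpha,x),$$
*where $\Phi$ is a Boolean combination of inequalities $\ell>0$ in parametric forms, are recursively enumerable.*

*Proof.* Write $\neg\Phi$ as a finite disjunction of systems $P_j$, each consisting of equations $\ell=0$ and strict inequalities $\ell>0$. Let $O_j(\alpha)$ be defined by the strict inequalities of $P_j$. We must recognize when there is an $\alpha$ for which no $P_j$ has an integer solution.

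A *presentation* consists of:

- indeterminates $\tau=(\tau_1,\dots,\tau_r)$, with $r\ge0$;
- a monic irreducible polynomial $p\in\mathbb Q(\tau)[Y]$;
- polynomials $\beta_1,\dots,\beta_k\in\mathbb Q(\tau)[Y]$.

Irreducibility over $\mathbb Q(\tau)$ is decidable by Kronecker's method, so presentations can be enumerated.

Regard $\beta$ as a tuple in the field $L=\mathbb Q(\tau)[Y]/(p)$. For $x\in\mathbb Q^n$, an equation $\ell(\beta,x)=0$ in $L$ is equivalent to a computable finite system of rational affine equations. To obtain it, reduce modulo $p$, clear denominators, and compare coefficients of monomials in $\tau$ and $Y$. Let $H_j\subseteq\mathbb R^n$ be defined by the rational equations obtained in this way from the equations of $P_j$.

Enumerate all presentations, together with certificates $\chi_j$ for the pairs $(O_j,H_j)$. For each such choice, let $E$ be the set of $t\in\mathbb R^r$ at which no denominator in $p$ or $\beta$ vanishes and
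$$\exists y\in\mathbb R\ \Big(p(t,y)=0\ \wedge\ \bigwedge_j\chi_j(\beta(t,y))\Big).$$
Accept if $E$ has nonempty interior. For $r=0$ this just means that $E$ is nonempty. The test is decidable by Tarski's theorem.

Suppose the procedure accepts. Then $E$ contains a tuple $t$ that is algebraically independent over $\mathbb Q$. Choose a corresponding $y$ and put $\alpha=\beta(t,y)$. Evaluation at $(t,y)$ embeds $L$ in $\mathbb R$. So the integer solutions of $P_j$ at $\alpha$ are exactly the integer points of $O_j(\alpha)\cap H_j$. There are none, by Lemma 4.5.

Conversely, suppose $\alpha$ witnesses the sentence. Choose a transcendence basis $t$ of $\mathbb Q(\alpha)$, and a primitive element $y$ of $\mathbb Q(\alpha)$ over $\mathbb Q(t)$. These give a presentation with $p(t,y)=0$ and $\alpha=\beta(t,y)$. No set $O_j(\alpha)\cap H_j$ has an integer point, so Lemma 4.5 gives certificates satisfied by $\alpha$. For this choice, $t\in E$.

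By quantifier elimination, $E$ is a Boolean combination of sign conditions on nonzero polynomials over $\mathbb Q$. None of these vanishes at $t$. Thus $E$ contains a neighbourhood of $t$, and the procedure accepts. ∎

### 4.3. Decidability for UL and IUL

**Theorem 4.7 (Decidability Theorem).** *Let $\Sigma$ be a finite set of structural clauses. The universal theory of the UL chains satisfying $\Sigma$ is decidable, and so is that of the IUL chains satisfying $\Sigma$. The algorithms are uniform in $\Sigma$.*

*Proof.* Let $\mathcal K$ be the class in question. It suffices to decide whether a diagram $\Delta$ has a solution in $\mathcal K$. The class $\mathcal K$ is finitely axiomatized in first-order logic, so the unsolvable diagrams are recursively enumerable.

A *template* assigns to each $t\in T$ a Boolean combination of affine inequalities whose coefficients are indeterminates $\alpha_i$. Real values for the indeterminates determine subsets $S_t$ of $\mathbb N^T$. By Theorems 3.6 and 4.3, $\Delta$ is solvable iff some template defines a realization for some real values.

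Substitute a template for the predicates in the universal sentence of Definition 3.5. Restrict its variables to $\mathbb N$ by inequalities. The arguments of the predicates are sums of variable and constant vectors, so all the resulting inequalities are in parametric forms. The existence of suitable values is therefore a sentence of the kind treated in Proposition 4.6.

Running through all templates shows that the solvable diagrams are recursively enumerable as well. Hence solvability is decidable. ∎

**Corollary 4.8.** *The following are decidable:*

1. *theoremhood and consequence from finitely many premises in **UL** and in **IUL**;*
2. *the equational and quasi-equational theories of semilinear commutative residuated lattices;*
3. *the universal theory of totally ordered BI algebras.*

*Proof.* Each instance of (1) is a universal sentence about chains.

For (2), a quasi-equation holds in all semilinear algebras iff it holds in all chains. Any commutative residuated chain embeds, by $a\mapsto{\downarrow}a$, in the bounded residuated chain of all its down-sets, where $f$ may be chosen arbitrarily. So the additional constants make no difference.

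For (3), a totally ordered BI algebra is a bounded commutative residuated chain equipped with Heyting implication. This operation sends $(a,b)$ to $\top$ if $a\le b$ and to $b$ otherwise, so it can be eliminated by cases. ∎

By contrast with (3), the equational theory of all BI algebras is undecidable [16].

## 5. Hardness

We now use Lemma 3.4 to build countermodels. In a chain, any two products of variables are comparable. Polynomially many variables give exponentially many pairs of products, and we store one truth value in the order of each pair.

### 5.1. Clause Schemata

A *schema* is a nonempty disjunction of literals $P(a_1,\dots,a_r)$ or $\neg P(a_1,\dots,a_r)$, with $r\ge1$, in which no predicate occurs twice. Each argument is $0$, $1$ or a parameter. Substituting bits for the parameters gives a *ground clause*, which we regard as a set of propositional literals. In this section, an *atom* is an expression $P(\alpha)$ with $\alpha$ a bit string.

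A finite set of schemata is *satisfiable* if one truth assignment to the atoms satisfies all its ground clauses. It is *sparse* if any two distinct ground clauses share at most one atom.

**Lemma 5.1.** *Satisfiability of sparse sets of schemata is NEXPTIME-hard.*

*Proof.* We reduce from exponential tiling. Take predicates $P_{t,\varepsilon}$ of arity $2n$, for tiles $t$ and $\varepsilon\in\{0,1\}$. For a cell $(x,y)$, let $t@(x,y)$ denote $P_{t,\varepsilon}$ applied to the binary expansions of $x$ and $y$, where $\varepsilon\equiv x+y\pmod 2$. Consider the following clauses:

- $\bigvee_t t@(x,y)$, for each cell;
- $\neg t@(x,y)\vee\neg t'@(x+1,y)$, for horizontally incompatible $t,t'$, and the vertical analogues;
- unit clauses prescribing the first $n$ tiles.

These are satisfiable iff a tiling exists. Given a satisfying assignment, choose in each cell a tile whose atom is true, taking the prescribed one where there is one.

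The set is sparse. Clauses of the first kind concern single, distinct cells. A clause of the second kind concerns two different cells and is determined by its two atoms.

Finally, these are the ground clauses of polynomially many schemata. Treat the last bit of each coordinate as a constant. A pair $(x,x+1)$ has one of the forms $(z01^j,z10^j)$ with $j<n$, or $(1^n,0^n)$. Adjacent cells have opposite parities, so no predicate is repeated within a schema. ∎

### 5.2. The Encoding

Fix a sparse set of schemata. We define a finite set $G$ of *tokens*, which also serve as propositional variables. A vector in $\mathbb N^G$ stands for the corresponding product of variables.

For each predicate $P$, argument position $l$, and bits $a,b$, there are a *key* $\kappa(P,b)$ and a *digit* $\delta(P,b,l,a)$. An atom $P(\alpha)$ has two *registers*,
$$R(P,b,\alpha)=\kappa(P,b)+\sum_l\delta(P,b,l,\alpha_l)\qquad(b=0,1).$$

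Let $C$ be a schema, and let $1,\dots,k$ be the parameters occurring in it. Below, $\sigma$ and $a$ are bits, $i$ is a parameter, $J$ is a set of one or two parameters, and $\pi:J\to\{0,1\}$. Each parameter belongs to exactly $k$ such sets $J$. The schema has its own tokens
$$o,\qquad s_\sigma,\qquad g_{\sigma,i},\qquad w_{i,a},\qquad p_{J,\pi},\qquad q_J,$$
which carry a superscript $C$ when necessary.

For a predicate $P$ of $C$, put $b_\sigma(P)=\sigma$ if $P$ occurs positively, and $b_\sigma(P)=1-\sigma$ otherwise. Let $D_{\sigma,i,a}$ be the sum of the digits $\delta(P,b_\sigma(P),l,a)$ over the positions $(P,l)$ occupied in $C$ by the parameter $i$. Let $D_\sigma$ be the sum of the digits $\delta(P,b_\sigma(P),l,a)$ over the positions $(P,l)$ occupied by a constant, where $a$ is that constant.

The *equations* of $C$ are
$$\begin{aligned}
&\text{(E1)}& g_{\sigma,i}&=k\,w_{i,a}+D_{\sigma,i,a},\\
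&\text{(E2)}& \sum_{i\in J}w_{i,\pi(i)}&=p_{J,\pi}+q_J,\\
&\text{(E3)}& s_\sigma+\sum_Jq_J&=o+D_\sigma+\sum_{P\text{ in }C}\kappa(P,b_\sigma(P)).
\end{aligned}$$
Read from left to right, (E1) chooses the value of a parameter and (E2) records the choices in pairs. Then (E3) releases the keys, once every record has been made.

Put $x_{C,\sigma}=s_\sigma+\sum_i g_{\sigma,i}$. For $c\in\{0,1\}^k$, let $C(c)$ be the resulting ground clause, and let $\alpha_P(c)$ be the argument string of $P$ in it. For a map $b$ from the predicates of $C$ to bits, put
$$\langle C,c,b\rangle=o+\sum_Jp_{J,c|_J}+\sum_{P\text{ in }C}R(P,b(P),\alpha_P(c)).$$
For every $c$, the vector $x_{C,\sigma}$ rewrites to $\langle C,c,b_\sigma\rangle$. This uses each equation at most once, from left to right.

Let $\eta$ be the product, over all equations $u=v$ of all schemata, of the formulas $(u\to v)\wedge1$ and $(v\to u)\wedge1$. Define
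$$\varphi=\bigvee_C\big((\eta*x_{C,1})\to x_{C,0}\big).$$
This formula is computable in polynomial time.

**Lemma 5.2.** *If the schemata are unsatisfiable, then $\varphi$ is a theorem of **UL**.*

*Proof.* Take a valuation in a UL chain. Declare $P(\alpha)$ true iff $R(P,0,\alpha)<R(P,1,\alpha)$. Some ground clause $C(c)$ is then false. For each of its literals, whether positive or negative, linearity of the order gives
$$R(P,b_1(P),\alpha_P(c))\le R(P,b_0(P),\alpha_P(c)).$$
Hence $\langle C,c,b_1\rangle\le\langle C,c,b_0\rangle$.

Rewrite $x_{C,1}$ to $\langle C,c,b_1\rangle$, apply this inequality, and rewrite $\langle C,c,b_0\rangle$ back to $x_{C,0}$. Each equation is used at most once in each direction. Each use is justified by its own factor of $\eta$, since $((u\to v)\wedge1)*u\le v$. The unused factors are at most $1$. Thus $\eta*x_{C,1}\le x_{C,0}$, and so $1\le\varphi$. ∎

### 5.3. A Dual Countermodel

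We first define a degree on $\mathbb N^G$ that the equations preserve. In the following linear forms, a token denotes its own coordinate. Put
$$n^C=o+s_0+s_1,\qquad \mu^C_{i,a}=\frac1k\Big(w_{i,a}+\sum_{J\ni i}\ \sum_{\pi(i)=a}p_{J,\pi}\Big).$$
Consider the following forms, for all values of their indices:
$$\begin{aligned}
&\text{(L1)}&&\textstyle\sum_C n^C,\\
&\text{(L2)}&&g^C_{0,i}+g^C_{1,i}+\mu^C_{i,0}+\mu^C_{i,1}-n^C,\\
&\text{(L3)}&&\textstyle\sum_\pi p^C_{J,\pi}-q^C_J-o^C,\\
&\text{(L4)}&&\delta(P,0,l,a)+\delta(P,1,l,a)-\textstyle\sum'\mu^C_{i,a}-\sum''o^C,\\
&\text{(L5)}&&\delta(P,b,l,0)+\delta(P,b,l,1)-\kappa(P,b)+\textstyle\sum'(g^C_{\sigma,i}-s^C_\sigma).
\end{aligned}$$
Here $\sum'$ ranges over the schemata $C$ that have a parameter in position $(P,l)$, and $i$ is that parameter. The sum $\sum''$ ranges over the schemata that have the constant $a$ there. In (L5), $\sigma$ is determined in each $C$ by $b_\sigma(P)=b$.

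Each form takes equal values on the two sides of each equation:

- In (E1), the loss of $g_{\sigma,i}$ is balanced by $\mu_{i,a}$ in (L2), and by the new digits in (L5). The new digits cancel $\mu_{i,a}$ in (L4).
- In (E2), every $\mu_{i,a}$ is unchanged, and $p_{J,\pi}$ cancels $q_J$ in (L3).
- In (E3), $n^C$ is unchanged, and $o$ replaces $q_J$ in (L3). The constant digits cancel $o$ in (L4). In (L5), a new key cancels a digit at a constant position and replaces $s_\sigma$ at a parameter position.

On every $x_{C,\sigma}$, the form (L1) has value $1$ and all the others vanish.

We also need a positive weight. Give keys, digits and the $q_J$ weight $1$. Give $w_{i,a}$ weight $2$, and give $p_{J,\pi}$ weight $2|J|-1$. Then (E2) preserves weight. Define the weight of $g_{\sigma,i}$ by (E1); it depends on neither $a$ nor $\sigma$. Fix a large integer $W$, and choose the weights of the $s^C_\sigma$ so that every $x_{C,\sigma}$ has weight $W$. Finally, define the weight of $o$ by (E3); it does not depend on $\sigma$. For $W$ large enough, all weights are positive.

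Let $\deg(x)$ be the tuple consisting of the weight of $x$, followed by the values of (L1)–(L5). Order degrees lexicographically. The map $\deg$ is additive and is preserved by the equations. All the $x_{C,\sigma}$ have the same degree $d_0$. Put
$$X=\{x\in\mathbb N^G\mid\deg(x)=d_0\}.$$
By (L1), each member of $X$ contains exactly one token of the form $o^C$, $s^C_0$ or $s^C_1$. Call it *open* in the first case.

**Lemma 5.3.** *Every open member of $X$ has the form $\langle C,c,b\rangle$.*

*Proof.* Suppose the vector contains $o^C$. For $C'\ne C$ we have $n^{C'}=0$, so (L2) and (L3) exclude all tokens belonging to $C'$.

For $C$ itself, (L3) gives $\sum_\pi p_{J,\pi}=1+q_J\ge1$ for each $J$. Hence $\mu_{i,0}+\mu_{i,1}\ge1$ for each $i$. By (L2), equality holds, and no token $g_{\sigma,i}$, $w_{i,a}$ or $q_J$ occurs. So there is exactly one token $p_{J,\pi}$ for each $J$.

Each parameter $i$ occurs in some position of $C$, so (L4) shows that $\mu_{i,a}$ is an integer. Therefore the maps $\pi$ that are present agree at $i$. They are thus the restrictions of a single $c\in\{0,1\}^k$.

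By (L4), there are no digits for predicates outside $C$. For $P$ in $C$ there is exactly one digit in each position $l$, and its value is $\alpha_P(c)_l$. By (L5), in each position the number of digits with first indices $(P,b)$ equals $\kappa(P,b)$. So there is exactly one key for each $P$ in $C$, all digits of $P$ match it, and there are no other keys. ∎

Now suppose that the schemata are satisfied by a truth assignment $\mathrm{val}$. In each ground clause choose a true literal, and call its atom *selected*. The choice depends only on the ground clause. We colour $X$ as follows.

- A vector containing some $s_0^C$ is *low*. One containing some $s_1^C$ is *high*.
- If $P(\alpha)$ is the selected atom of $C(c)$, then $\langle C,c,b\rangle$ is *high* when $b(P)=\mathrm{val}(P(\alpha))$, and *low* otherwise.

Define
$$S=\{x\in\mathbb N^G\mid\deg(x)>d_0\}\ \cup\ \{x\in X\mid x\text{ is low}\}.$$

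**Lemma 5.4.** *For each equation $u=v$ and each $n\in\mathbb N^G$, we have $u+n\in S$ iff $v+n\in S$.*

*Proof.* The two vectors have the same degree, so we may assume that both lie in $X$.

Each side of (E1) and (E2) contains a token $g_{\sigma,i}$, $w_{i,a}$ or $q_J$. By Lemma 5.3, neither vector is open in these cases. Both then contain the same token $s^C_\sigma$, so they have the same colour.

For (E3), one vector contains $s_\sigma$. By Lemma 5.3 the other is $\langle C,c,b_\sigma\rangle$ for some $c$. The selected literal of $C(c)$ is true, so this vector is high iff $\sigma=1$. ∎

**Lemma 5.5.** *The one-element family $(S)$ is a linear system.*

*Proof.* Suppose $x+y=u+v$, with $x,y\in S$ and $u,v\notin S$. The degrees of $x,y$ are at least $d_0$, and those of $u,v$ are at most $d_0$. So all four vectors lie in $X$, with $x,y$ low and $u,v$ high. Tokens $s_0$ occur only in low vectors, and tokens $s_1$ only in high ones. Hence all four vectors are open.

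Write $x=\langle C,c,b\rangle$ and $y=\langle C',c',b'\rangle$. We claim that, after exchanging $u$ and $v$ if necessary, $u$ has first components $(C,c)$ and $v$ has first components $(C',c')$. If $C\ne C'$, or if $(C,c)=(C',c')$, this is immediate from the tokens $o$ and $p_{J,\pi}$. Otherwise $C=C'$ and $c_i\ne c'_i$ for some $i$. Let $u$ be the vector whose parameter $i$ has value $c_i$. The tokens for $J=\{i,j\}$ then force its parameter $j$ to have value $c_j$, for every $j$. The remaining tokens give $c'$ for $v$. This proves the claim.

Let $A=P(\alpha)$ be the selected atom of $C(c)$, and let $e=\mathrm{val}(A)$. On the keys and digits of $P$, the vector $u-x$ equals
$$R(P,e,\alpha)-R(P,1-e,\alpha).$$
These two registers have no token in common. Since $y-v=u-x$, the vector $y$ contains $R(P,e,\alpha)$. Thus $A$ occurs in $C'(c')$, and $b'(P)=\mathrm{val}(A)$. As $y$ is low, $A$ is not the selected atom $B$ of $C'(c')$. In particular, the two ground clauses are distinct.

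The same argument, applied to $x-u=v-y$, shows that $B$ occurs in $C(c)$. So two distinct ground clauses share the distinct atoms $A$ and $B$. This contradicts sparseness. ∎

**Lemma 5.6.** *If the schemata are satisfiable, then $\varphi$ fails in a finite IMTL chain.*

*Proof.* By Lemmas 5.5 and 3.4, the complex algebra of $(S)$, with $f=S$, is an IUL chain.

Weights are positive and come first in the degree. Therefore $S$ is cofinite and $S+\mathbb N^G\subseteq S$. It follows that every basic set contains $S$, so $f=\bot$. It also follows that $S-n=\mathbb N^G$ whenever $n\in S$. So there are finitely many basic sets, and the only one containing $0$ is $\mathbb N^G$. Thus the chain is finite and $1=\top$.

Interpret each token $t$ by $[t]$. By Lemma 3.4(2), a vector $m$ then has value $[m]$. By Lemma 5.4, the two sides of each equation have equal values, so $\eta$ has value $1$. For every $C$ we have $x_{C,0}\in S$ and $x_{C,1}\notin S$, so $[x_{C,1}]\not\subseteq[x_{C,0}]$. Every disjunct of $\varphi$ therefore has value below $1$, and so does $\varphi$. ∎

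**Theorem 5.7 (Hardness Theorem).** *Every set of formulas that contains the theorems of **UL** and is contained in the theorems of **IMTL** is coNEXPTIME-hard under polynomial-time many-one reductions.*

*Proof.* By Lemmas 5.2 and 5.6, $\varphi$ belongs to such a set iff the schemata are unsatisfiable. Apply Lemma 5.1. ∎

**Corollary 5.8.** *None of **UL**, **IUL**, **MTL** and **IMTL** is in coNP. The same holds for the equational theory of semilinear commutative residuated lattices, with or without integrality.*

*Proof.* By the nondeterministic time hierarchy theorem [9], $\mathrm{NP}\ne\mathrm{NEXPTIME}$. For the second assertion, note that $\varphi$ uses none of $f$, $\bot$ and $\top$. ∎

## 6. Conclusions and Further Work

We have translated satisfiability in commutative residuated chains into universal conditions on subsets of $\mathbb N^d$. The sets that arise are polyhedral, which makes **UL**, **IUL** and their structural extensions decidable. They can also encode exponentially large propositional problems, which places **MTL** outside coNP.

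We have not determined the exact complexity of any of these logics. The algorithm of Theorem 4.7 interleaves two enumerations, and we have no explicit bound on its running time. Obtaining one along these lines would require bounds on the templates and certificates that a solvable diagram needs. For **MTL**, a wide gap remains between coNEXPTIME and the Ackermannian bound of [2].

A second question is whether real coefficients can be avoided. Particular realizations need them, but we do not know whether every solvable diagram also has a realization definable in Presburger arithmetic. If it does, Section 4.2 could be replaced by a decision procedure for that theory.
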